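\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Step}{\texttt{Step}}
\newcommand{\Chain}{\texttt{Chain}}
\newcommand{\mybox}[1]{\medskip\noindent\fbox{\parbox{0.98\textwidth}{#1}}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{Breaking the Polylogarithmic Barrier for Independent Sets in Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that, in an $r$-uniform hypergraph with $n$
vertices and an independent set of size $n/k$, finds an independent set of size
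$n^{\Omega(1/(r^2\log r\,\log k))}$. For $r=3$ the best previous bound was
$n^{\Omega(1/k^2)}$. For $r\ge4$, to our knowledge, no polynomial bound valid for every
constant $k$ was known. The algorithm resembles Sherman's approach to {\sc sparsest cut}: a
chaining argument that seems to need an expensive black-box solver is replaced by a chain
that can be sampled, and that succeeds often enough.

We also approximate the independence number and the chromatic number of any hypergraph
with polynomially many edges within $n/2^{\Omega(\sqrt{\log n})}$. Earlier ratios saved
only a polylogarithmic factor over $n$, even for $3$-uniform hypergraphs.
\end{abstract}

\section{Introduction}
We study the problem of choosing many items while avoiding a list of forbidden
combinations. The input is a hypergraph $H$ on a set $V$ of $n$ vertices. Its \emph{rank}
is the size of its largest edge, and it is \emph{$r$-uniform} if all edges have size $r$. A
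set of vertices is \emph{independent} if it contains no edge. The {\sc independent set}
problem asks for a largest such set, whose size is written $\alpha(H)$. The {\sc coloring}
problem asks for a partition of $V$ into as few independent sets as possible; here edges
are assumed to have size at least two. Both problems are NP-hard already for graphs.
All logarithms are to base two.

Earlier algorithms come in two kinds. The first kind bounds the approximation ratio on all
inputs. For graphs, Feige approximated {\sc independent set} within
$O(n(\log\log n)^2/\log^3n)$ \cite{Feige}, and Lovett recently used additive combinatorics
to reach $n/2^{\Omega((\log n)^{1/3})}$ in quasi-polynomial time \cite{Lovett}. Less is
known for larger edges. Following Hofmeister and Lefmann \cite{HL}, Halld\'orsson obtained
the ratio $O(n/\log n)$ for {\sc independent set} \cite{Hall}, and Krivelevich and Sudakov
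obtained $O(n(\log\log n)^2/\log^2n)$ for {\sc coloring} $r$-uniform hypergraphs \cite{KS}.
We know of no later improvement to either bound.

The second kind assumes that $\alpha(H)\ge n/k$ for a constant $k$, and looks for an
independent set of polynomial size. In graphs one can find $n^{\Omega(1/k)}$ vertices
\cite{BH,AK}. Hypergraphs are harder, because a large edge puts no direct constraint on
any pair of its vertices. For $3$-uniform hypergraphs, Krivelevich, Nathaniel and Sudakov
handled $k<2$ \cite{KNS}, and Chlamt\'a\v{c} went slightly beyond $k=2$ using the Lasserre
hierarchy \cite{Chl}. Chlamt\'a\v{c} and Singh then handled every constant $k$, finding
$n^{\Omega(1/k^2)}$ vertices from level $\Theta(k^2)$ of a semidefinite hierarchy \cite{CS}.
For $r\ge4$, polynomial bounds are known under stronger promises such as
$2$-colorability \cite{AKMR,CF}. To our knowledge it has been open whether an independent
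set of size $n/100$ in a $4$-uniform hypergraph is enough to find one of size
$n^{\Omega(1)}$.

\subsection{This Paper.}
We show that it is enough, for every uniformity and every constant density. The edges need
not even have bounded size, provided there are polynomially many of them. In the next two
theorems $b\ge2$ is fixed, $n$ is large in terms of $b$, and the algorithms are randomized
and succeed with high probability. An $r$-uniform hypergraph satisfies the hypothesis with
$b=r$.

\begin{theorem}\label{main}
There are a constant $c_b=\Omega(1/(b^2\log b))$ and a polynomial-time algorithm with the
following property. If $H$ has at most $n^b$ edges and $\alpha(H)\ge n/k$, where
$2\le k\le 2^{\sqrt{c_b\log n}}$, then the algorithm finds an independent set of size at
least $n^{c_b/\log k}$.
\end{theorem}

\begin{theorem}\label{ratio}
On hypergraphs with at most $n^b$ edges, {\sc independent set} and {\sc coloring} can be
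approximated in polynomial time within $n/2^{\Omega(\sqrt{\log n})}$. Moreover, for some
$c'_b=\Omega(1/(b^2\log b))$ and all $2\le k\le2^{\sqrt{c'_b\log n}}$, a $k$-colorable such
hypergraph can be colored in polynomial time with $2n^{1-c'_b/\log k}$ colors.
\end{theorem}

For $3$-uniform hypergraphs the exponent $\Omega(1/k^2)$ of \cite{CS} becomes
$\Omega(1/\log k)$, and the degree of the running time no longer depends on $k$. Nothing in
the proofs excludes graphs, but our subject is edges of size three or more.

The strategy has a parallel in Sherman's work on {\sc sparsest cut} \cite{Sherman}. He showed that
the chains in the analysis of Arora, Rao and Vazirani \cite{ARV} can be sampled, with a
chain of length $R$ succeeding at rate $e^{-O(R^2)}$, and that the sampler can then replace
a black-box solver. We carry out a similar conversion for a different chain. We borrow the
aim of avoiding an expensive solver rather than his lemmas, and we do not use Gaussian isoperimetry.

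Two further ideas are borrowed. Positivity turns a downward deviation into an upward one,
which then gives a density increment: this is the ``unbalancing'' step of Kelley and Meka
\cite{KM}, used for matrices in \cite{KLM}. Minimizing a norm over a relaxation forces the
solution to correlate with a hidden set: this is a device from list decoding
\cite{KKK,BKS}. The closest results to ours are those of \cite{CS} and \cite{Lovett}. See
also \cite{BHK}, where independent sets in expanders are found by exploiting
larger-than-random second moments.

Section \ref{CHAINS} explains the chain and states our main technical result, theorem
\ref{link}. Section \ref{ALG} gives the algorithm and derives theorem \ref{main} from
theorem \ref{link}, which is proved in section \ref{PROOF}. Theorem \ref{ratio} is proved in
section \ref{COLOR}, and section \ref{END} lists some questions.

\section{\label{CHAINS}Density Chains}
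Fix an independent set $I$, unknown to the algorithm. Its \emph{density} in a nonempty set
$U\subseteq V$ is $|I\cap U|/|U|$. We would like to shrink $U$ repeatedly so that the
density keeps rising. It cannot rise above one, so the process must get stuck, and we
arrange that it gets stuck only by finding an independent set of a target size $D$. The
next two subsections are motivation; the proofs do not depend on them.

\subsection{Using a Black-Box Hierarchy}
Think of a solution to a high level of the Lasserre hierarchy as a distribution over
independent sets, and suppose each vertex appears with probability $p$. For a tuple $A$ of
$d$ vertices, let $f(A)$ be the probability that all of them appear, divided by $p^d$.

Start with a graph. If much less than a $1/D^2$ fraction of the pairs are edges, then $D$
random vertices are independent. Otherwise $f=0$ on a noticeable fraction of pairs. Since
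$f-1$ is a covariance matrix, we can write $f(x,y)=1+v_x\cdot v_y$. Replacing $v_y$ by
$-v_y$ turns $f$ into $2-f$, and this reflection cannot increase an even moment. It plays
the part that the symmetry between opposite directions plays in \cite{ARV,Sherman}. It
follows that the $j$-th norm of $f$ is nearly $2$ or more, for some $j=O(\log D)$. So
conditioning on a single vertex, as in \cite{BRS}, raises the probabilities of many others.
A chain of $O(\log k)$ such steps would raise them to one.

For an edge of size $r$, the value of $f$ may be $1$ on every proper subtuple. We therefore
view an $r$-tuple as a pair of $(r/2)$-tuples. Either $f$ drops markedly from the halves to
the whole, and the reflection applies, or $f$ is already somewhat below $1$ on a half, and
we descend into that half. The deficit we can tolerate shrinks by a factor of about four
with each descent. There are $\log r$ descents, so the loss is polynomial in $r$.

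The trouble is the cost. Every link of the chain consumes levels of the hierarchy, so the
running time is $n^{\Omega(\log k)}$.

\subsection{Using a Sampled Chain}
We instead solve a small program afresh at every link, and guess the link at random. An
arbitrary solution will not do, since the places where it is large need have nothing to do
with $I$. We choose the solution that minimizes a sum of high moments. The moments of $I$
itself are feasible, so moving towards them cannot lower the objective. This forces $I$ to
be over-represented on the tuples where $f$ is large. Fixing all but one coordinate of such
a level set at random then has a fair chance of giving a set of vertices in which $I$ is
denser.

\subsection{Results.}
From now until the end of section \ref{PROOF}, except in the proof of theorem \ref{main},
$H$ has rank at most $r=2^h$ with $h\ge1$. We set
\[
w=2r^2(h+1),\qquad D=2^\lambda\ge 8w\quad(\lambda\text{ an integer}),\qquad J=32w\lambda .
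\]

\begin{theorem}\label{link}
There is a randomized procedure \Step, running in time $n^{O(r)}$, that takes a set
$U\subseteq V$ with $|U|\ge D^5$. For every independent set $I$ whose density $p$ in $U$ is
at least $1/D$, one of the following holds.
\begin{enumerate}
\item \Step\ halts with a list of $D$ vertices. With probability at least $1/2$ they are
distinct and form an independent set.
\item \Step\ returns a random set $U'\subseteq U$. Let $\G$ be the event that $U'$ is
nonempty and that the density $p'$ of $I$ in $U'$ satisfies
\[ p'\ge 2^{1/w}p\qquad\text{and}\qquad |U'|\ge (p/p')^J\,|U| . \]
Then $\E\left[\one_\G\,(p'/p)^J\right]\ge1$.
\end{enumerate}
\end{theorem}

A link may thus gain a little density with fair probability, or a lot with small
probability. In both cases a gain of $\gamma$ costs at most $\gamma^J$, in size and in
probability, so a whole chain costs at most $k^J$. For $k=D=2^R$ and fixed $r$ this is
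$2^{O(R^2)}$. As in \cite{Sherman}, we can afford $R=\Theta(\sqrt{\log n})$.

\section{\label{ALG}The Algorithm}
The \emph{levels} are $d=1,2,4,\ldots,r$. Sums over $d$ run over the $h$ levels $d\ge2$. We
write $\mu$ for the uniform measure on $U^d$. An expectation of a function on $U^d$ is taken
under $\mu$. For $d\ge2$ put
\[
\eps_d=\frac{d^2}{w},\qquad \tau_d=1+\frac{\eps_d}{2},\qquad j_d=\frac{16w\lambda}{d}.
\]
Each $j_d$ is an even integer, and since $D\ge8w$,
\begin{equation}\label{easy}
\eps_d\le\tfrac14,\qquad j_d\le D^2,\qquad hr\le D,\qquad h+2\le D .
\end{equation}
For $0\le\eps\le1/4$, both $1+\eps/2$ and $(1+\eps)/(1+\eps/2)$ are at least $2^{\eps/2}$.
Since $\eps_dj_d=16d\lambda$, this gives
\begin{equation}\label{powers}
\tau_d^{\,j_d}\ge D^{8d},\qquad \left(\frac{1+\eps_d}{\tau_d}\right)^{j_d}\ge D^{8d}.
\end{equation}

\subsection{The Program}
The variables are functions $f_d:U^d\to\R$, one for each level. For $d\ge2$ we regard $f_d$
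as a matrix with rows and columns indexed by $U^{d/2}$, and require it to be symmetric. In
that context $f_{d/2}$ is regarded as a column vector.

\begin{defn}
The set $\P(U)$ consists of all $f=(f_1,f_2,f_4,\ldots,f_r)$ such that:
\begin{enumerate}
\item[(a)] $0\le f_d\le 2D^d$ at every level;
\item[(b)] $\E f_1\ge 1-1/(2w)$;
\item[(c)] $f_d\succeq f_{d/2}\,f_{d/2}^{\,T}$ at every level $d\ge2$;
\item[(d)] $f_r(A)\le1/4$ whenever the entries of $A\in U^r$ include an edge of $H$.
\end{enumerate}
\end{defn}
By Schur complements, (c) is a semidefinite constraint, so $\P(U)$ is convex. We minimize the
convex function
\[
\Phi(f)=\sum_d\frac{\tau_d}{j_d}\,M_d(f),\qquad\text{where}\quad
M_d(f)=\E\left[(f_d/\tau_d)^{j_d}\right].
\]
Suppose that $I$ is independent with density $p\ge1/D$ in $U$. Let $g:U\to\R$ equal $1/p$ on
$I$ and $0$ elsewhere, and let $g_d(x_1,\ldots,x_d)=g(x_1)\cdots g(x_d)$. Then
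$0\le g_d\le D^d$ and $\E g_d=1$, and $(g_1,g_2,\ldots,g_r)\in\P(U)$. At a minimizer, the
derivative of $\Phi$ towards this point is nonnegative. An approximate version is enough.

\begin{lemma}\label{solve}
There is a deterministic algorithm, running in time $n^{O(r)}$, that takes $U$ with
$|U|\ge D^5$ and either fails or outputs $f\in\P(U)$. If $I$ and $g$ are as above, it does
not fail, and
\begin{equation}\label{opt}
\sum_d\E\left[(f_d/\tau_d)^{j_d-1}(g_d-f_d)\right]\ge-1 .
\end{equation}
\end{lemma}
This is a routine use of the ellipsoid method, and we prove it in appendix \ref{SOLVE}.

\subsection{Sampling a Chain}

\mybox{
\Step$(U)$
\begin{itemize}
\item Compute $f$ by lemma \ref{solve}. Abort if that fails.
\item If $\Phi(f)\le h+2$, let $T=\{x\in U:f_1(x)\ge1-1/w\}$. Halt with $D$ independent
uniform samples from $T$.
\item Otherwise pick, uniformly at random, a level $d\ge2$, a threshold
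$t\in[\tau_d,D^d]$, a position $i\le d$, and vertices $x_1,\ldots,x_d\in U$. Return
\[ U'=\{x\in U: f_d(x_1,\ldots,x_{i-1},x,x_{i+1},\ldots,x_d)\ge t\}. \]
\end{itemize}
}

The procedure \Chain$(U,\ell)$ applies \Step\ up to $\ell$ times, each time to the set
returned by the previous call. It stops when \Step\ halts or aborts, or when the set has
fewer than $D^5$ vertices. It \emph{succeeds} if it halts with $D$ distinct vertices that
form an independent set, which is easy to check.

\begin{lemma}\label{chain}
Let $I$ be independent with density $p\ge1/D$ in $U$. If $|U|\ge D^5p^{-J}$ and
$\ell>w\log(1/p)$, then \Chain$(U,\ell)$ succeeds with probability at least $p^J/2$.
\end{lemma}
\begin{proof}
We use induction on $\ell\ge1$ and apply theorem \ref{link} to the first call. In case 1 the
probability of success is at least $1/2$. In case 2, on the event $\G$ we have $p'\ge1/D$,
\[ |U'|\ge(p/p')^J|U|\ge D^5(p')^{-J},\qquad\text{and}\qquad \ell-1>w\log(1/p')\ge0 . \]
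The event $\G$ has positive probability, so case 2 cannot occur when $\ell=1$. For $\ell>1$
the induction hypothesis applies on $\G$, and the probability of success is at least
$\E[\one_\G\,(p')^J/2]\ge p^J/2$.
\end{proof}

\begin{lemma}\label{rank}
Suppose $\alpha(H)\ge n/k$, where $2\le k\le D$, and suppose $n\ge D^{33w\log k}$. Then an
independent set of size $D$ can be found with high probability in time $n^{O(r)}$.
\end{lemma}
\begin{proof}
We have $D^5k^J=D^{5+32w\log k}\le n$. By lemma \ref{chain},
\Chain$(V,\lfloor w\log k\rfloor+1)$ succeeds with probability at least
$k^{-J}/2\ge1/(2n)$. Run it $n^2$ times.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $r$ be the least power of two that is at least $2b+2$. Define $w$ from $r$ as above, and
set $c_b=1/(800w)$.

Keep each vertex independently with probability $n^{-1/2}$, and let $H'$ be the induced
hypergraph, with $n'$ vertices. The expected number of surviving edges of size more than $r$
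is at most $n^b\cdot n^{-b-1}=1/n$. Since $k=n^{o(1)}$, Chernoff bounds show that with
probability $1-o(1)$ we have $n'\ge n^{1/3}$ and $\alpha(H')\ge n'/(2k)$, while $H'$ has rank
at most $r$. Assume all of this holds.

Let $\lambda=\lfloor\log n/(200w\log k)\rfloor=\lfloor4c_b\log n/\log k\rfloor$ and
$D=2^\lambda$. Since $\log(2k)\le2\log k$, we have $D^{33w\log(2k)}\le n^{1/3}\le n'$. The
hypothesis $\log^2k\le c_b\log n$ gives
\[ \lambda\ge\frac{2c_b\log n}{\log k}\ge2\sqrt{c_b\log n}\ge2\log k . \]
Hence $D\ge2k$ and $D\ge n^{c_b/\log k}$, and $D\ge8w$ for large $n$. Lemma \ref{rank},
applied to $H'$ with $2k$ in place of $k$, finds $D$ vertices that are independent in $H'$
and therefore in $H$. Repetition makes the failure probability as small as we like.
\end{proof}

\section{\label{PROOF}Proof of Theorem \ref{link}}
Fix $U$, $I$, $p$ and $g$, and let $f$ be the output of lemma \ref{solve}. We show that case
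1 holds if $\Phi(f)\le h+2$, and that case 2 holds otherwise.

\subsection{Reflection}
The only use of positive semidefiniteness is the following form of unbalancing.

\begin{lemma}\label{reflect}
Let $m$ be a vector and $F$ a symmetric matrix, both indexed by a finite set, with
$F\succeq mm^T$. If $A$ and $B$ are independent uniform indices and $j\ge1$ is an integer,
then
\[ \E\left[(2m_Am_B-F_{AB})^j\right]\le\E\left[F_{AB}^{\,j}\right]. \]
\end{lemma}
\begin{proof}
Choose vectors $v_A$ with $v_A\cdot v_B=F_{AB}-m_Am_B$, and define
\[ P=\E_A\left[(m_A,v_A)^{\otimes j}\right],\qquad
   Q=\E_A\left[(m_A,-v_A)^{\otimes j}\right]. \]
Then $\|P\|^2=\|Q\|^2=\E[F_{AB}^{\,j}]$ and $P\cdot Q=\E[(2m_Am_B-F_{AB})^j]$. The claim is
the Cauchy--Schwarz inequality.
\end{proof}

\subsection{When the Objective is Small}
For every level $d$ let $\delta_d=d^2(1+\log d)/w$. These numbers are increasing, and
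\[ \delta_1=\frac1w,\qquad\delta_r=\frac12,\qquad \delta_d-4\delta_{d/2}=\eps_d\quad(d\ge2). \]

\begin{defn}
A tuple $A\in U^d$ is \textbf{deficient} if $f_d(A)<1-\delta_d$. For $d\ge2$, it is
\textbf{critical} if it is deficient but neither its first half nor its second half is. We
write $C_d$ for the set of critical $d$-tuples.
\end{defn}
The set $T$ in \Step\ consists of the vertices that are not deficient.

\begin{lemma}\label{few}
For every level $d\ge2$ we have $\mu(C_d)\le D^{-8d}M_d(f)$.
\end{lemma}
\begin{proof}
If $(A,B)$ is critical, with halves $A,B\in U^{d/2}$, then
\[
2f_{d/2}(A)f_{d/2}(B)-f_d(A,B)\ge2(1-\delta_{d/2})^2-(1-\delta_d)
\ge1+\delta_d-4\delta_{d/2}=1+\eps_d .
\]
Apply lemma \ref{reflect} to constraint (c) with $j=j_d$. Since $j_d$ is even, the tuples
that are not critical contribute nonnegative terms. Hence
\[ \mu(C_d)(1+\eps_d)^{j_d}\le\E\left[f_d^{\,j_d}\right]=\tau_d^{\,j_d}M_d(f), \]
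and \eqref{powers} finishes the proof.
\end{proof}

\begin{lemma}\label{small}
If $\Phi(f)\le h+2$, then with probability at least $3/4$ the $D$ samples from $T$ are
distinct and form an independent set.
\end{lemma}
\begin{proof}
By (a) and (b),
\[ 1-\frac1{2w}\le\E f_1\le1-\frac1w+2D\mu(T), \]
so $\mu(T)\ge1/(4wD)\ge D^{-2}$. Thus $|T|\ge D^3$, and two samples coincide with
probability at most $1/D$.

By \eqref{easy} we have $M_d(f)\le j_d\Phi(f)\le D^3$. Lemma \ref{few} then shows that a
uniform tuple from $T^d$ is critical with probability at most $D^{2d}\cdot D^{3-8d}$. There
are at most $D^d$ ordered choices of $d$ distinct positions in the list of samples. So the
probability that some such choice, at some level, gives a critical tuple is at most
$\sum_dD^{3-5d}\le hD^{-7}\le1/D$.

Suppose neither event occurs, and that the samples contain an edge. Since $r\le D$, we can
extend the edge to a tuple $A$ of $r$ distinct samples. By (d), $A$ is deficient. Replace the
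current tuple by a deficient half for as long as it has one. We cannot reach level $1$,
because all samples lie in $T$. So we stop at a critical tuple of distinct samples, a
contradiction. The total failure probability is at most $2/D\le1/4$.
\end{proof}

\subsection{When the Objective is Large}
For $d\ge2$ and $t\ge0$, define the level set and its \emph{surplus} by
\[ L_{d,t}=\{A\in U^d:f_d(A)\ge t\},\qquad s_d(t)=\E\left[\one_{L_{d,t}}\,(g_d-t)\right]. \]
A positive surplus means that the fraction of tuples of $L_{d,t}$ lying in $I^d$ exceeds
$tp^d$. We write $z_+=\max\{z,0\}$. The next lemma turns optimality into surplus.

\begin{lemma}\label{surplus}
If $\Phi(f)>h+2$, then
\[ \sum_d\int_{\tau_d}^{D^d}j_d\,t^{j_d}\,s_d(t)_+\,\mathrm dt\ \ge\ 1 . \]
\end{lemma}
\begin{proof}
Fix $d$ and drop it from the subscripts of $j$, $\tau$, $M$, $L$ and $s$. Let
$\kappa(t)=(j-1)\tau^{1-j}t^{j-2}$, so that $\int_0^z\kappa=(z/\tau)^{j-1}$ for $z\ge0$. Then
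\[
\E\left[(f_d/\tau)^{j-1}g_d\right]=\int_0^\infty\kappa(t)\,\E[\one_{L_t}g_d]\,\mathrm dt .
\]
The range $t<\tau$ contributes at most $1$, because $\E g_d=1$. For $t\ge\tau$ write
$\E[\one_{L_t}g_d]=s(t)+t\mu(L_t)$, and note that
\[
\int_0^\infty\kappa(t)\,t\,\mu(L_t)\,\mathrm dt
=\frac{j-1}{j}\,\tau^{1-j}\,\E\left[f_d^{\,j}\right]=\left(1-\frac1j\right)\tau M .
\]
Since $\E[(f_d/\tau)^{j-1}f_d]=\tau M$, we obtain
\[
\E\left[(f_d/\tau)^{j-1}(g_d-f_d)\right]\le
1-\frac{\tau M}{j}+\int_\tau^\infty\kappa(t)\,s(t)_+\,\mathrm dt .
\]
Sum this over the $h$ levels and use \eqref{opt}. The integrals add up to at least
$\Phi(f)-h-1\ge1$. Finally, $\kappa(t)\le jt^j$ for $t\ge\tau\ge1$, and $s(t)\le0$ for
$t\ge D^d$ because $g_d\le D^d$.
\end{proof}

We next pass from tuples to vertices. Condition on the choice of $d$ and $t$ in \Step, and
put $\gamma=t^{1/d}$. Call the returned set $U'$ \emph{good} if
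\[ e(U'):=\E\left[\one_{U'}\,(g-\gamma)\right]>0\qquad\text{and}\qquad
\mu(U')\ge\gamma^{-J}. \]

\begin{lemma}\label{fiber}
For every $d\ge2$ and $t\in[\tau_d,D^d]$,
\[ \Pr[U'\text{ is good}\mid d,t]\ \ge\ \frac{s_d(t)_+}{d\,D^{d-1}}-D\gamma^{-J}. \]
\end{lemma}
\begin{proof}
We use the telescoping identity
\[
g_d(x_1,\ldots,x_d)-t=\sum_{i=1}^d\Big(\gamma^{d-i}\prod_{l<i}g(x_l)\Big)\big(g(x_i)-\gamma\big).
\]
The coefficient in the $i$-th term does not depend on $x_i$. It lies in $[0,D^{d-1}]$,
because $\gamma\le D$ and $0\le g\le D$. Multiply the identity by $\one_{L_{d,t}}$ and take
expectations, averaging the $i$-th term over $x_i$ first. That inner average is the
coefficient times $e(U')$, where $U'$ is the set that \Step\ returns for position $i$ and the
other coordinates. Therefore
\[ s_d(t)_+\le d\,D^{d-1}\,\E\left[e(U')_+\mid d,t\right]. \]
We always have $e(U')\le\E g=1$ and $e(U')\le D\mu(U')$. In particular
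$e(U')_+\le D\gamma^{-J}$ whenever $U'$ is not good. So
$\E[e(U')_+\mid d,t]\le\Pr[U'\text{ is good}\mid d,t]+D\gamma^{-J}$.
\end{proof}

We can now finish the proof of theorem \ref{link}. If $\Phi(f)\le h+2$, lemma \ref{small}
gives case 1, so assume $\Phi(f)>h+2$. If $U'$ is good, it is nonempty, and $e(U')>0$ says
exactly that $p'>\gamma p$. Also
\[ \gamma\ge\tau_d^{1/d}\ge2^{\eps_d/(2d)}=2^{d/(2w)}\ge2^{1/w}, \]
and $\mu(U')\ge\gamma^{-J}\ge(p/p')^J$. Thus $\G$ holds whenever $U'$ is good.

Since $J=2dj_d$, \eqref{powers} gives $\gamma^J=t^{2j_d}\ge D^{8d}t^{j_d}$. Each level is
chosen with probability $1/h$, and $t$ then has probability density at least $D^{-d}$ on
$[\tau_d,D^d]$. By lemma \ref{fiber},
\begin{align*}
\E\left[\one_\G\,(p'/p)^J\right]
&\ge\E\left[\gamma^J\,\Pr[U'\text{ is good}\mid d,t]\right]\\
&\ge\sum_d\frac{D^{8d}}{h\,d\,D^{2d-1}}\int_{\tau_d}^{D^d}t^{j_d}s_d(t)_+\,\mathrm dt\ -\ D .
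\end{align*}
By \eqref{easy} we have $hdj_d\le D^3$, so the factor in front of the integral is at least
$j_dD^{6d-2}\ge j_dD^{10}$. Lemma \ref{surplus} now shows that the expectation is at least
$D^{10}-D\ge2$, which gives case 2.\hfill$\square$

\subsection{Using Fair Coins}
The real threshold $t$ need not be sampled exactly. The set $L_{d,t}$ takes at most
$|U|^d+1$ values as $t$ varies, and their probabilities are rationals with $n^{O(r)}$ bits.
So $n^{O(r)}$ fair coins suffice to give every outcome of \Step\ at least two thirds of its
ideal probability. We proved case 1 with $3/4$ in place of $1/2$, and case 2 with $2$ in
place of $1$, so theorem \ref{link} is unaffected.

\section{\label{COLOR}Approximation Ratios and Coloring}
\begin{proof}[Proof of theorem \ref{ratio}]
For {\sc independent set}, let $k=2^{\sqrt{c_b\log n}}$, so that $n^{c_b/\log k}=k$. If
$\alpha(H)\ge n/k$, theorem \ref{main} finds $k$ independent vertices. Otherwise a single
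independent vertex is within a factor $n/k$ of optimal. In both cases the ratio is at most
$n/k$.

For {\sc coloring}, let $c'_b=c_{2b}/2$, and let $H$ be $k$-colorable with
$2\le k\le2^{\sqrt{c'_b\log n}}$. Suppose $n'\ge\sqrt n$ vertices are still uncolored. They
induce a hypergraph with at most $(n')^{2b}$ edges and an independent set of size at least
$n'/k$, and $\log^2k\le c_{2b}\log n'$. Theorem \ref{main} finds an independent set of size
at least $n^{c'_b/\log k}$ among them, and we give it a new color. Once fewer than $\sqrt n$
vertices remain, each gets its own color. The total is at most
$n^{1-c'_b/\log k}+\sqrt n\le2n^{1-c'_b/\log k}$.

For the ratio, run this algorithm with $k=2^{\sqrt{c'_b\log n}}$, and use $n$ colors if it
fails. If the chromatic number is at most $k$, we use at most $2n/k$ colors. Otherwise $n$
colors are within a factor $n/k$ of optimal.
\end{proof}

\section{\label{END}Final Remarks}
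The saving $2^{\Omega(\sqrt{\log n})}$ in theorem \ref{ratio} cannot be increased by very
much, since lower bounds for graphs apply. Khot and Ponnuswami rule out the ratio
$n/2^{(\log n)^{3/4+\eps}}$ unless NP has randomized quasi-polynomial time algorithms
\cite{KP}. Tulsiani gives integrality gaps of $n/2^{O(\sqrt{\log n\log\log n})}$ for
{\sc independent set} that survive super-polylogarithmically many levels of the Lasserre
hierarchy \cite{Tul}.

We do not know the right dependence on $r$. Our factor $r^2\log r$ comes from the recurrence
$\delta_d=4\delta_{d/2}+\eps_d$. For $2$-colorable hypergraphs, an exponent of order $1/r$
is achievable \cite{AKMR,CF}. Can one find $n^{\Omega(1/(r\log k))}$ vertices in general?

Our algorithm uses randomness in an essential way, as trying all links at every step takes
time superpolynomial in $n$ once $k$ is unbounded. It would be interesting to obtain theorem
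\ref{ratio} deterministically.

\appendix
\section{\label{SOLVE}Proof of Lemma \ref{solve}}
We use the ellipsoid method in the following standard form \cite{GLS}. Suppose a convex set
has an exact separation oracle, lies in a known box, and contains a ball of known radius
$\rho$ with unknown center. Suppose a convex function and its gradient can be evaluated
exactly at rational points, and that the function is bounded by $B$ in absolute value on the
set. Then one can find a point of the set whose value is within $\eta$ of the minimum. The
time is polynomial in the dimension, the cost of the oracles, the encoding length of the box,
and $\log(B/(\rho\eta))$. We run the method for that long, and report failure if it finds no
feasible point.

Constraint (a) supplies the box. Constraint (c) can be separated exactly by Gaussian
elimination, and the other constraints are linear. It remains to exhibit the ball and to
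choose $\eta$.

Let $u=|U|$ and $K=(4uD)^r$. Put $\eta_r=1/K$, $\eta_{d/2}=\eta_d/K^2$, and
$\rho=\eta_1/K$. Define $f^*_1=g+\eta_1$, and for $d\ge2$ define
$f^*_d=g_d+\eta_d(\one\one^T+\mathrm{Id})$. Let $f$ be any point, symmetric at each level
$d\ge2$, whose entries are within $\rho$ of those of $f^*$. Then $0\le f_d-g_d\le3\eta_d$
entrywise at every level, which gives (a), (b) and (d).

For (c), the entries of $f_{d/2}f_{d/2}^{\,T}-g_d$ are at most $9\eta_{d/2}D^{d/2}$ in
absolute value, so this matrix has operator norm at most $K\eta_{d/2}$. The matrix
$f_d-f_d^*$ has operator norm at most $u^{d/2}\rho\le\eta_{d/2}$. Hence
\[
f_d-f_{d/2}f_{d/2}^{\,T}\succeq\big(\eta_d-(K+1)\eta_{d/2}\big)\,\mathrm{Id}\succeq0 .
\]
So $\P(U)$ contains a ball of radius $\rho$, and $\log(1/\rho)=O(hr\log n)$.

Let $B=\sum_dj_d(2D^d)^{j_d}$, so that $\log B=O(J\lambda)$ and $0\le\Phi\le B$ on $\P(U)$.
Compute $f\in\P(U)$ with $\Phi(f)$ within $\eta=1/(2B)$ of the minimum. None of $\rho$, $B$
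and $\eta$ depends on $I$, and the time taken is $n^{O(r)}$.

For $0\le\theta\le1$, let $\psi(\theta)$ be the value of $\Phi$ at the point with components
$f_d+\theta(g_d-f_d)$. That point lies in $\P(U)$, and $\psi''\le B$ on $[0,1]$. Therefore
\[
-\frac1{2B}\le\psi(1/B)-\psi(0)\le\frac{\psi'(0)}{B}+\frac1{2B}.
\]
This gives $\psi'(0)\ge-1$, which is \eqref{opt}.\hfill$\square$
\end{document}
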